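\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{Id}}

\title[Rulings of flat hypersurfaces below Borisov's exponent]{Rulings of flat hypersurfaces of class $C^{1,\alpha}$ below Borisov's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every $C^{1,\alpha}$ isometric immersion of a domain of $\R^n$ into
$\R^{n+1}$ is ruled if $\alpha>n/(2n-1)$. More precisely, for every $\alpha>1/2$ it
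has rulings of codimension $\lfloor\alpha/(2\alpha-1)\rfloor$, however large $n$ is.
Hence the Nash--Kuiper theorem for $n$-dimensional hypersurfaces fails above the
exponent $n/(2n-1)$. This is Borisov's $2/3$ for $n=2$, equals $3/5$ for $n=3$, and
tends to $1/2$. In the same range we obtain a cylinder theorem for complete flat
hypersurfaces and the rigidity of $S^n$ in $S^{n+1}$. The proof combines a
transgression formula for the Brouwer degree with an inversion of the graph of the
immersion in a pseudo-Euclidean space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $n\geq2$, let $U\subset\R^n$ be open, and let $y:U\to\R^{n+1}$ be an isometric
immersion of the Euclidean metric,
\begin{equation}\label{eq:iso}
Dy^TDy=\id\,,
\end{equation}
with unit normal $\nu:U\to S^n$. If $y$ is of class $C^2$, the Gauss equation forces
$D\nu$ to have rank at most one. It follows that the tangent space is constant along
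pieces of hyperplanes, and that a complete flat hypersurface is a cylinder over a
plane curve \cite{HN}. If $y$ is only of class $C^1$, nothing of this remains: by
\cite{Nash,Kuiper}, a ball can be immersed isometrically into an arbitrarily small
ball. We ask how much of the classical picture is present in the classes
$C^{1,\alpha}$.

\begin{definition}
The immersion $y$ is \emph{$m$-ruled} if every point of $U$ is the center of a flat
$m$-dimensional disc in $U$ on which $Dy$ is constant.
\end{definition}

For $1/2<\alpha\leq1$ we set
\[
r(\alpha)=\left\lfloor\frac{\alpha}{2\alpha-1}\right\rfloor .
\]
Thus $r(\alpha)<j$ if and only if $\alpha>j/(2j-1)$. For instance, $r(\alpha)=1$ for
$\alpha>2/3$, and $r(\alpha)=2$ for $3/5<\alpha\leq2/3$.

\begin{theorem}\label{thm:ruled}
Let $n/(2n-1)<\alpha\leq1$, and let $y\in C^{1,\alpha}_\loc(U;\R^{n+1})$ satisfy
\eqref{eq:iso}. Then $y$ is $(n-r(\alpha))$-ruled.
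\end{theorem}

The codimension of the rulings does not depend on $n$. So \emph{every} exponent
$\alpha>1/2$ forces rulings once the dimension is large enough.

Since there are rulings through every point, they cannot all be short. This gives the
next theorem. Its first part is the degree formula of Behr and Olbermann
\cite[Theorem 1]{BO} for flat metrics, with $n/(2n-1)$ in place of $n/(n+1)$ and with
no restriction on the parity of $n$.

\begin{theorem}\label{thm:local}
Let $y$ and $\alpha$ be as in Theorem \ref{thm:ruled}.
\begin{enumerate}[(i)]
\item If $W\Subset U$ is open, then $\nu(\overline W)=\nu(\partial W)$. In
particular, $\deg(\nu,W,z)=0$ for all $z\in S^n\setminus\nu(\partial W)$.
\item If $U$ is the unit ball, then $y(U)$ is not contained in any ball of radius less
than one.
\end{enumerate}
\end{theorem}

By (ii), the short embedding $x\mapsto(x/2,0)$ of the unit ball is not a uniform limit
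of $C^{1,\alpha}$ isometric immersions if $\alpha>n/(2n-1)$. Hence the Nash--Kuiper
theorem is false in this range. For complete manifolds we obtain the following.

\begin{theorem}\label{thm:global}
Let $n/(2n-1)<\alpha\leq1$ and $r=r(\alpha)$.
\begin{enumerate}[(i)]
\item Up to rigid motions of $\R^n$ and $\R^{n+1}$, every isometric immersion
$y\in C^{1,\alpha}_\loc(\R^n;\R^{n+1})$ is a cylinder,
\[
y(x',x'')=(y_0(x'),x'')\,,\qquad x'\in\R^r,\quad x''\in\R^{n-r},
\]
over an isometric immersion $y_0:\R^r\to\R^{r+1}$. In particular, no closed flat
$n$-manifold has a $C^{1,\alpha}$ isometric immersion into $\R^{n+1}$.
\item Every $C^{1,\alpha}$ isometric immersion of the unit sphere $S^n$ into the unit
sphere $S^{n+1}$ is the restriction of a linear isometry.
\end{enumerate}
\end{theorem}

\subsection{Scientific context}
It is a long-standing problem to find the H\"older exponent at which isometric
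immersions of codimension one pass from flexibility to rigidity. One candidate is
$1/2$, see \cite[Question 36]{Gromov17}. It is supported by the results of
\cite{DI,CI}, where $1/2$ is shown to be critical for the preservation of the
Levi-Civita connection.

On the flexible side, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} proved the
Nash--Kuiper theorem on $n$-dimensional domains for $\alpha<1/(n^2+n+1)$, a range
announced by Borisov. It was enlarged to $\alpha<1/5$ for surfaces in \cite{DIS}, to
$\alpha<1/(n^2-n+1)$ by Cao, Hirsch and Inauen \cite{CHI}, and to $\alpha<1/(2n-1)$ by
Inauen \cite{Inauen}. Together with Theorem \ref{thm:local}, the last result places the
supremum $\alpha_n$ of the exponents for which that theorem holds in the interval
\[
\frac1{2n-1}\leq\alpha_n\leq\frac n{2n-1}\,.
\]

On the rigid side, Borisov \cite{Borisov} treated positively curved surfaces for
$\alpha>2/3$. A short proof through a formula for the degree of the Gauss map is given
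in \cite{CDS}, and Newell and Nguyen \cite{NN} have extended the result to
$C^1\cap W^{1+2/3,3}$. Behr and Olbermann \cite{BO} carried the degree formula over to
even dimensions, for $\alpha>n/(n+1)$. The result closest to ours is due to De Lellis
and Pakzad \cite{DP}, who proved that flat surfaces are developable for $\alpha>2/3$;
this is the case $n=2$ of Theorem \ref{thm:ruled}. In higher dimensions, developability
has been proved for immersions with integrable second derivatives of sufficiently high
power \cite{LP,JP}. The smooth versions of Theorem \ref{thm:global} go back to
\cite{Tompkins,HN,OS}. We know of no published obstruction to flexibility with a
H\"older exponent below $2/3$. Note also that the exponent of \cite{BO} increases to
$1$ with the dimension, whereas ours decreases to $1/2$.

Two ideas enter the proof. The first concerns the degree. After mollification at scale
$\e$, the derivative of the Gauss map has size $\e^{\alpha-1}$, and the connection
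forms have size $\e^{2\alpha-1}$. Thus the former is large and the latter are small. In
Chern's formula \cite{Chern}, which is the one used in \cite{BO}, a single connection
form is paired with $n-1$ large factors when the test function depends on the Gauss
map. We integrate by parts repeatedly, until the proportion is reversed. Trading
factors of low weight for factors of high weight is the principle behind Rumin's
complex and the H\"older estimates on Carnot groups of Gromov and Pansu
\cite{Gromov96,Pansu}. Our bookkeeping with anticommuting variables is borrowed from
\cite{MQ}.

The second idea replaces the planar topology that leads from vanishing degree to
rulings when $n=2$. The graph of $y$ is a totally null submanifold of a pseudo-Euclidean
space, and inversions of that space preserve this property. If some point lies on no
ruling, we obtain a family of vector fields of nonzero degree. After an inversion,
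their zeros become the preimages of a point under the gradient of another solution.

We do not determine $\alpha_n$, and we do not improve the exponent $2/3$ for surfaces.
The argument needs the domain and the target to have the same constant curvature. It
therefore does not settle the rigidity question for positively curved hypersurfaces of
$\R^{n+1}$ raised in \cite{BO}.

\subsection{Plan of the paper}
Section \ref{sec:lit} recalls facts about the degree and about convex sets, introduces
null coordinates, and proves a form of Borisov's estimate for parallel transport.
Section \ref{sec:degree} contains the transgression formula, the inversion, and a bound
for the size of the union of the tangent planes. In Section \ref{sec:proofs} these are
combined in Proposition \ref{prop:hull}, from which the three theorems follow.

\subsection{Notation}
For $p,q\in\R^n$, the matrix $p\otimes q$ has entries $p_iq_j$, and
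$p\wedge q=p\otimes q-q\otimes p$. The matrix $Dw$ has entries $(Dw)_{ki}=\partial_iw_k$.
We fix a standard mollifier $\varphi\in C_c^\infty(B_1)$, and write
$\psi_\e=\e^{-n}\psi(\cdot/\e)$ for kernels and $f_\e=\varphi_\e*f$ for other functions.
The symbols $\lesssim$ and $O(\cdot)$ involve constants that may depend on the maps under
consideration, but not on the points or the small parameters in the estimate. An
estimate for pairs of points holds \emph{locally} if every point has a neighborhood in
which it holds for all pairs. The convex hull is denoted by $\conv$, and
$n$-dimensional Hausdorff measure by $\H^n$.

\section{Results from the literature}\label{sec:lit}

\subsection{The Brouwer degree}
Let $W\subset\R^n$ be open and bounded, $u\in C^0(\overline W;\R^n)$ and
$p\notin u(\partial W)$. We use the homotopy invariance, additivity and excision
properties of $\deg(u,W,p)$, for which we refer to \cite{FG}. If $u$ is smooth, and if
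$\phi\in C_c^\infty(\R^n)$ has integral one and is supported in the component of
$\R^n\setminus u(\partial W)$ that contains $p$, then
\begin{equation}\label{eq:deg}
\deg(u,W,p)=\int_W\phi(u)\,\d u^1\wedge\dots\wedge\d u^n\,.
\end{equation}

\subsection{Convex sets and short maps}
A compact convex subset of $\R^n$ is the convex hull of its extreme points. A nonempty
closed convex set that contains no line has an extreme point. A closed convex cone
other than $\{0\}$ that contains no line has an extreme ray. See \cite[\S18]{Rock} for
these facts. The next lemma is the Euclidean case of the usual splitting argument.

\begin{lemma}\label{lem:split}
Let $C\subset\R^n$ be convex, let $y:C\to\R^{n+1}$ be $1$-Lipschitz, and let
$\ell(x)=Lx+\ell(0)$ with $L^TL=\id$. Then $F=\{x\in C:y(x)=\ell(x)\}$ is convex. If
$C=\R^n$ and $F$ contains a line with direction $e$, then for all $x\in\R^n$ and
$t\in\R$,
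\[
(y(x)-\ell(x))\cdot Le=0\,,\qquad y(x+te)=y(x)+tLe\,.
\]
\end{lemma}

\begin{proof}
A $1$-Lipschitz map that preserves the distance of two points is affine on the segment
between them. Hence $F$ is convex. Let $a+\R e\subset F$ and $|e|=1$. In the inequality
$|y(x)-\ell(a)-tLe|^2\leq|x-a-te|^2$ the terms quadratic in $t$ cancel, so the linear
terms must agree. This is the first identity. It shows that $y(x+te)-y(x)$, a vector of
length at most $|t|$, has the component $t$ in direction $Le$. This gives the second
identity.
\end{proof}

\subsection{Null coordinates}\label{sec:null}
We use the classical device of passing from two isometric maps to their sum and their
difference. Let $y\in C^{1,\alpha}_\loc(U;\R^{n+1})$ satisfy \eqref{eq:iso}, and fix a
point of $U$. After rigid motions we may assume that this point is $0$, that $y(0)=0$,
and that $Dy(0)h=(h,0)$. Write $y=(y',y_{n+1})$ and put
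\begin{equation}\label{eq:coord}
\xi=\tfrac12(x+y')\,,\qquad v=y_{n+1}\,,\qquad w=y'-x\,.
\end{equation}
This linear change of variables in $\R^{2n+1}$ turns $|y|^2-|x|^2$ into the quadratic
form
\[
Q(\xi,v,w)=2\,\xi\cdot w+v^2\,.
\]
We write $\langle\cdot,\cdot\rangle$ for the associated bilinear form. Since
$D\xi(0)=\id$, the graph of $y$ coincides near the origin with the graph of a
$C^{1,\alpha}$ map $\xi\mapsto(v,w)$. By \eqref{eq:iso}, $Q$ vanishes on the tangent
spaces of this graph.

From now on we denote the independent variable of $(v,w)$ by $x$ again, and abbreviate
\[
u=\nabla v\,,\qquad A=Dw\,,\qquad Y(x)=(x,v(x),w(x))\,.
\]
The vanishing of $Q$ on the tangent spaces reads
\begin{equation}\label{eq:vk}
A+A^T+u\otimes u=0\,.
\end{equation}
This is the homogeneous von K\'arm\'an system, see \cite{LewP} for $n=2$. Note that no
linearization has taken place. By a \emph{solution} on an open set $V\subset\R^n$ we
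mean a pair $(v,w)\in C^{1,\alpha}_\loc(V;\R\times\R^n)$ that satisfies \eqref{eq:vk}.

For $a,b\in V$ let
\[
\Delta(a,b)=-Q(Y(b)-Y(a))=-2(b-a)\cdot(w(b)-w(a))-(v(b)-v(a))^2\,.
\]
If the solution comes from $y$, then $\Delta$ is the squared distance of two points of
$U$ minus the squared distance of their images. If the segment $[a,b]$ lies in $V$,
then \eqref{eq:vk} gives, with $f(t)=v(a+t(b-a))$,
\begin{equation}\label{eq:pos}
\Delta(a,b)=\int_0^1f'(t)^2\,\d t-\Big(\int_0^1f'(t)\,\d t\Big)^2\geq0\,.
\end{equation}

\subsection{Borisov's estimate}
The tangential part of an increment of $Dy$ is twice as regular as the normal part.
This goes back to \cite{Borisov}; see also \cite{CDS,DI}. We include a proof of the
version that we need.

\begin{lemma}\label{lem:borisov}
Every solution satisfies, locally,
\begin{equation}\label{eq:borisov}
\big|A(x')-A(x)+u(x)\otimes(u(x')-u(x))\big|\lesssim|x'-x|^{2\alpha}\,.
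\end{equation}
\end{lemma}

\begin{proof}
Fix $x,x'$, put $\rho=|x'-x|$, and define
\[
\tilde w(z)=w(z)+v(z)\,u(x)-\tfrac12(u(x)\cdot z)\,u(x)\,.
\]
The left hand side of \eqref{eq:borisov} equals $|D\tilde w(x')-D\tilde w(x)|$. By
\eqref{eq:vk}, the symmetric part of $D\tilde w$ is
\[
e=-\tfrac12(u-u(x))\otimes(u-u(x))\,,
\]
and its $C^{0,\alpha}$ seminorm on $B_{3\rho}(x)$ is $O(\rho^\alpha)$. In the sense of
distributions,
$\partial_i\partial_j\tilde w_k=\partial_ie_{jk}+\partial_je_{ik}-\partial_ke_{ij}$.
Hence, for every fixed $\psi\in C_c^\infty(B_1)$,
\begin{equation}\label{eq:kernel}
|\psi_\e*D^2\tilde w|\lesssim\rho^\alpha\e^{\alpha-1}\qquad\text{on }B_{2\rho}(x)
\text{ for }0<\e\leq\rho\,.
\end{equation}
Taking $\psi=\varphi$ and $\e=\rho$, we get
$|D\tilde w_\rho(x')-D\tilde w_\rho(x)|\lesssim\rho^{2\alpha}$. Moreover,
$\partial_\e\varphi_\e=-\sum_i\partial_i\psi^i_\e$ with $\psi^i(z)=z_i\varphi(z)$. So
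\eqref{eq:kernel} yields $|\partial_\e D\tilde w_\e|\lesssim\rho^\alpha\e^{\alpha-1}$.
Integration over $0<\e<\rho$ gives $|D\tilde w_\rho-D\tilde w|\lesssim\rho^{2\alpha}$
on $B_{2\rho}(x)$, and the claim follows.
\end{proof}

\section{The degree of horizontal maps, inversions, and tangent planes}\label{sec:degree}

\subsection{Horizontal maps and their degree}
The following condition says that $u$ has an $\alpha$-H\"older lift to the free Carnot
group of step two.

\begin{definition}
Let $V\subset\R^n$ be open. A map $u\in C^{0,\alpha}_\loc(V;\R^n)$ is \emph{horizontal}
if there is a continuous field $\omega$ of skew matrices on $V$ such that, locally,
\begin{equation}\label{eq:hor}
|\omega(x')-\omega(x)-u(x)\wedge u(x')|\lesssim|x'-x|^{2\alpha}\,.
\end{equation}
\end{definition}

By Lemma \ref{lem:borisov}, the gradient $u$ of a solution is horizontal, with
$\omega=A^T-A$. We first prove an inequality for smooth maps.

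\begin{lemma}\label{lem:trans}
Let $W\subset\R^n$ be open, let $u\in C^\infty(W;\R^n)$, and let
$\theta^{ij}=-\theta^{ji}$ be smooth one-forms on $W$ with
$\d\theta^{ij}=\d u^i\wedge\d u^j$. If $\phi\in C_c^\infty(\R^n)$ and
$u^{-1}(\operatorname{supp}\phi)$ is compact, then
\[
\Big|\int_W\phi(u)\,\d u^1\wedge\dots\wedge\d u^n\Big|
\leq C(n)\int_W|D^{n-1}\phi(u)|\,|Du|\,|\theta|^{n-1}\,\d x\,.
\]
\end{lemma}

\begin{proof}
Adjoin to the algebra of differential forms on $W$ generators $\psi_1,\dots,\psi_n$
that anticommute with each other and with the $\d x_i$, and put $\d\psi_i=0$. We omit
wedge signs. Let
\[
a=\sum_i\d u^i\,\psi_i\,,\qquad\Theta=-\sum_{i,j}\theta^{ij}\,\psi_i\psi_j\,.
\]
Then $a$ is even, $\Theta$ is odd, $\d a=0$ and $\d\Theta=a^2$.

Fix $\zeta\in\R^n$ and put $f=\zeta\cdot u$. Let $\iota$ be the odd derivation that
vanishes on differential forms and satisfies $\iota\psi_k=\zeta_k$. Then $\iota^2=0$,
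$\iota\d=-\d\iota$ and $\iota a=-\d f$. The element $\tau=\iota\Theta$ is even, and
\[
\iota\tau=0\,,\qquad\d\tau=-\iota(a^2)=2\,\d f\,a\,.
\]
Define
\[
S_m=\tau^ma^{n-m}\quad(0\leq m\leq n-1)\,,\qquad
T_m=\d f\,\Theta\,\tau^ma^{n-2-m}\quad(0\leq m\leq n-2)\,.
\]
Let $0\leq m\leq n-2$. The element $\Theta\tau^ma^{n-1-m}$ has degree $n+1$ in the
$\psi_i$, so it vanishes. Applying $\iota$ to it, we find
\[
S_{m+1}=(n-1-m)\,T_m\,.
\]
Therefore, with the convention $T_{-1}=0$,
\begin{equation}\label{eq:trans}
\begin{split}
\d\big(e^f\,\Theta\,\tau^ma^{n-2-m}\big)&=e^f\,(T_m+S_m+2m\,T_{m-1})\\
&=e^f\Big(\frac{S_{m+1}}{n-1-m}+\frac{n+m}{n-m}\,S_m\Big).
\end{split}
\end{equation}
Both coefficients in the last line are nonzero.

The elements $S_m$ and $\Theta\tau^ma^{n-2-m}$ are homogeneous polynomials of degree
$m$ in $\zeta$. Identity \eqref{eq:trans} remains valid if every factor
$\zeta^\gamma e^{\zeta\cdot u}$ in it is replaced by $(\partial^\gamma\phi)(u)$. Indeed,
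the resulting identity is linear in a finite jet of $\phi$ at each point, it holds for
the exponentials, and their jets span the space of all jets.

Let $I_m$ be the integral over $W$ of the coefficient of $\psi_1\cdots\psi_n$ in the
form obtained from $e^fS_m$ in this way. All forms now have compact support, so Stokes'
theorem shows that $I_m$ is a constant multiple of $I_{m+1}$ for $0\leq m\leq n-2$.
Finally, $I_0=\pm n!\int_W\phi(u)\,\d u^1\wedge\dots\wedge\d u^n$, while each term in
the integrand of $I_{n-1}$ is the product of a derivative of $\phi$ of order $n-1$, of
$n-1$ forms $\theta^{ij}$, and of one form $\d u^k$.
\end{proof}

\begin{proposition}\label{prop:degree}
Let $n/(2n-1)<\alpha\leq1$, and let $u\in C^{0,\alpha}_\loc(V;\R^n)$ be horizontal. Then
$\deg(u,W,p)=0$ for every open $W\Subset V$ and every $p\notin u(\partial W)$.
\end{proposition}

\begin{proof}
For small $\e$, define on $W$
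\[
\theta_\e^{ij}=\tfrac12\big(u_\e^i\,\d u_\e^j-u^j_\e\,\d u^i_\e-\d\omega_\e^{ij}\big)\,.
\]
Then $\d\theta_\e^{ij}=\d u^i_\e\wedge\d u^j_\e$. The derivatives of $\varphi_\e$ have
mean zero, so \eqref{eq:hor} gives
\[
\d\omega^{ij}_\e(x)=u^i(x)\,\d u_\e^j(x)-u^j(x)\,\d u^i_\e(x)+O(\e^{2\alpha-1})\,.
\]
Since $|u_\e-u|\lesssim\e^\alpha$ and $|Du_\e|\lesssim\e^{\alpha-1}$, we conclude that
$|\theta_\e|\lesssim\e^{2\alpha-1}$.

Choose $\phi\in C_c^\infty(\R^n)$ with integral one, supported in a closed ball around
$p$ that does not meet $u(\partial W)$. For small $\e$, this ball does not meet
$u_\e(\partial W)$ either, and $\deg(u,W,p)=\deg(u_\e,W,p)$. By \eqref{eq:deg} and
Lemma \ref{lem:trans},
\[
|\deg(u,W,p)|\lesssim\e^{\alpha-1}\,\e^{(n-1)(2\alpha-1)}=\e^{(2n-1)\alpha-n}\,,
\]
which tends to zero with $\e$.
\end{proof}

\subsection{Inversion of a solution}
To a solution $(v,w)$ we associate the functions
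\[
g=\tfrac12Q(Y)=x\cdot w+\tfrac12v^2\,,\qquad s=v-x\cdot u\,.
\]
From $\nabla g=w+A^Tx+vu$ and \eqref{eq:vk} we obtain
\begin{equation}\label{eq:gs}
\nabla g=w-Ax+su\,,\qquad g-x\cdot\nabla g=\tfrac12s^2\,.
\end{equation}

\begin{lemma}\label{lem:inv}
The map $\hat u=u-2s^{-1}\nabla g$ is horizontal on the open set $\{g\neq0,\ s\neq0\}$.
\end{lemma}

\begin{proof}
On this set, consider $\hat Y=(\hat x,\hat v,\hat w)=Y/g$. For $h\in\R^n$ we have
$\langle Y,\partial_hY\rangle=\partial_hg$ and $Q(Y)=2g$. Hence
\[
Q(\partial_h\hat Y)=\frac{Q(\partial_hY)}{g^2}-\frac{2(\partial_hg)^2}{g^3}
+\frac{2g\,(\partial_hg)^2}{g^4}=0\,.
\]
Next, $D\hat x=g^{-2}(g\,\id-x\otimes\nabla g)$. By \eqref{eq:gs}, its determinant is
$g^{-n-1}s^2/2\neq0$. So $\hat x$ is a local coordinate of class $C^{1,\alpha}$, and in
this coordinate $(\hat v,\hat w)$ is a solution.

We compute the gradient of $\hat v$ with respect to $\hat x$. By \eqref{eq:gs},
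$x\cdot\hat u=v-2g/s$, and therefore
\[
D\hat x^T\hat u=g^{-2}\big(g\hat u-(x\cdot\hat u)\nabla g\big)
=g^{-2}(gu-v\nabla g)=\nabla\hat v\,.
\]
So the gradient is $\hat u$. The derivative of $\hat w$ with respect to $\hat x$ is
$\hat A=D\hat w\,(D\hat x)^{-1}$, which is defined and continuous on all of
$\{g\neq0,\ s\neq0\}$. Lemma \ref{lem:borisov}, applied in the coordinate $\hat x$,
gives \eqref{eq:hor} for $\hat u$ and $\hat\omega=\hat A^T-\hat A$. Since
$x\mapsto\hat x$ is locally Lipschitz, the estimate also holds in the coordinate $x$.
\end{proof}

\subsection{Tangent planes}
The affine tangent plane of the graph at $Y(x)$ meets the space $\{0\}\times\R^{n+1}$
in the point $(0,\mathcal E(x))$, where
\[
\mathcal E(x)=\big(v(x)-x\cdot u(x),\ w(x)-A(x)x\big)\in\R\times\R^n\,.
\]

\begin{lemma}\label{lem:sard}
Let $n/(2n-1)<\alpha\leq1$, let $(v,w)$ be a solution on $V$, and let $K\subset V$ be
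compact. Then $\H^n(\mathcal E(K))=0$. Consequently, $\mathcal P\setminus\mathcal E(K)$
is connected and dense in $\mathcal P$ for every open convex set
$\mathcal P\subset\R^{n+1}$.
\end{lemma}

\begin{proof}
Let $x,x'\in K$ with $|x'-x|\leq\rho$, where $\rho$ is small, and put
$t=-(u(x')-u(x))\cdot x'=O(\rho^\alpha)$. By Taylor's formula and Lemma
\ref{lem:borisov},
\[
\begin{split}
\mathcal E(x')-\mathcal E(x)&=\big(t,\ -(A(x')-A(x))x'\big)+O(\rho^{1+\alpha})\\
&=t\,(1,-u(x))+O(\rho^{2\alpha})\,.
\end{split}
\]
Thus $\mathcal E(K\cap B_\rho(x))$ lies within distance $O(\rho^{2\alpha})$ of a segment
of length $O(\rho^\alpha)$. It is covered by $O(\rho^{-\alpha})$ balls of radius
$\rho^{2\alpha}$. Hence $\mathcal E(K)$ is covered by $O(\rho^{-n-\alpha})$ such balls.
Since $\rho^{-n-\alpha}\rho^{2\alpha n}=\rho^{(2n-1)\alpha-n}\to0$, we get
$\H^n(\mathcal E(K))=0$.

In particular, the compact set $\mathcal E(K)$ has no interior. Let $P_0\neq P_1$ be
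points of $\mathcal P\setminus\mathcal E(K)$. The orthogonal projection of
$\mathcal E(K)$ to $(P_1-P_0)^\perp$ is a null set. So there are arbitrarily small
translates of the segment $[P_0,P_1]$ that avoid $\mathcal E(K)$, and $P_0,P_1$ lie in
the same component of $\mathcal P\setminus\mathcal E(K)$.
\end{proof}

Finally we show that the tangent plane cannot twist around a straight segment.

\begin{lemma}\label{lem:twist}
Let $\alpha>1/2$, and let $y\in C^{1,\alpha}_\loc(U;\R^{n+1})$ satisfy \eqref{eq:iso}.
If $y$ is affine on a segment in $U$, then $Dy$ is constant on this segment.
\end{lemma}

\begin{proof}
It suffices to show that the tangent space of the graph is locally constant along the
segment. By Section \ref{sec:null}, we may therefore consider a solution $(v,w)$ on a
ball and a segment on which $Y$ is affine. Let $a,b$ be two points of this segment. For
$x\in\{a,b\}$ put
\[
T_xh=(h,\,u(x)\cdot h,\,A(x)h)\,,\qquad N_x=(0,1,-u(x))\,.
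\]
Then $\langle T_xh,T_xh'\rangle=0$ and $\langle T_xh,N_x\rangle=0$ for all $h,h'$.
Integrating \eqref{eq:borisov} along $[x,x+h]$, we get
\[
Y(x+h)=Y(x)+T_xh+\rho_x(h)N_x+O(|h|^{1+2\alpha})\,,
\]
where $\rho_x(h)=v(x+h)-v(x)-u(x)\cdot h=O(|h|^{1+\alpha})$.

The vector $Y(b)-Y(a)$ equals both $T_a(b-a)$ and $T_b(b-a)$. So it is null, and it is
orthogonal to $T_ah$, $T_bh$, $N_a$ and $N_b$. Since $1+2\alpha>2$, inequality
\eqref{eq:pos} yields
\[
\begin{split}
0\geq Q\big(Y(b+h)-Y(a+h)\big)&=Q(T_bh-T_ah)+o(|h|^2)\\
&=\big((u(b)-u(a))\cdot h\big)^2+o(|h|^2)\,.
\end{split}
\]
Hence $u$ is constant on the segment. By \eqref{eq:borisov}, the restriction of $A$ to
the segment is then locally H\"older continuous with exponent $2\alpha>1$, so it is
constant as well.
\end{proof}

\section{Proof of Theorems \ref{thm:ruled}, \ref{thm:local} and \ref{thm:global}}\label{sec:proofs}

The main step is the following statement about the system \eqref{eq:vk}.

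\begin{proposition}\label{prop:hull}
Let $n\geq2$ and $n/(2n-1)<\alpha\leq1$. Let $B\subset\R^n$ be an open ball centered at
$0$, and let $(v,w)$ be a solution on a neighborhood of $\overline B$. Then
\[
0\in\conv\{x\in\partial B:\Delta(0,x)=0\}\,.
\]
\end{proposition}

\begin{proof}
Adding constants to $v$ and $w$ changes neither \eqref{eq:vk} nor $\Delta$, so we assume
$v(0)=0$ and $w(0)=0$. For $P=(b,c)\in\R\times\R^n$, let $g_P$ and $s_P$ be the
functions associated to the solution $(v-b,w-c)$:
\[
g_P=x\cdot(w-c)+\tfrac12(v-b)^2\,,\qquad s_P=v-b-x\cdot u\,.
\]
We argue by contradiction, and suppose that $0$ is not in the convex hull of the compact
set $Z=\{x\in\partial B:\Delta(0,x)=0\}$, which may be empty.

\medskip
\noindent\emph{Step 1: A family of vector fields of nonzero degree.} There is
$c_0\in\R^n$ with $c_0\cdot x>0$ for all $x\in Z$. By \eqref{eq:pos} and compactness,
\[
g_{(0,\e c_0)}(x)=-\tfrac12\Delta(0,x)-\e\,c_0\cdot x<0\qquad\text{for all }x\in\partial B
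\]
if $\e>0$ is small. Since $g_P(x)$ is a convex function of $P$, the set
\[
\mathcal P=\{P\in\R^{n+1}:g_P<0\text{ on }\partial B\}
\]
is open and convex. It contains a point with $b=0$, and hence points with $b>0$ and
points with $b<0$. For $P\in\mathcal P$, the second identity in \eqref{eq:gs} gives
$x\cdot\nabla g_P\leq g_P<0$ on $\partial B$. Therefore
\begin{equation}\label{eq:total}
\deg(\nabla g_P,B,0)=(-1)^n\,.
\end{equation}

\medskip
\noindent\emph{Step 2: Splitting the degree.} Let $\Sigma=\mathcal E(\overline B)$. The
first identity in \eqref{eq:gs} can be written as
\[
(s_P,\ \nabla g_P-s_Pu)=\mathcal E-P\,.
\]
So for $P\notin\Sigma$, the functions $s_P$ and $\nabla g_P$ have no common zero in
$\overline B$. For $P\in\mathcal P\setminus\Sigma$ we may thus define
\[
d_\pm(P)=\deg\big(\nabla g_P,\ B\cap\{\pm s_P>0\},\ 0\big)\,,
\]
and \eqref{eq:total} becomes
\begin{equation}\label{eq:sum}
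d_+(P)+d_-(P)=(-1)^n\,.
\end{equation}

Let $P_0\in\mathcal P\setminus\Sigma$. There is $\delta>0$ such that, for all $P$ near
$P_0$, the zeros of $\nabla g_P$ in $\overline B$ lie in $B\cap\{|s_{P_0}|>\delta\}$, and
$|s_P-s_{P_0}|<\delta$. By excision, $d_\pm(P)$ can then be computed on the fixed sets
$B\cap\{\pm s_{P_0}>\delta\}$. Hence $d_\pm$ are locally constant. By Lemma
\ref{lem:sard}, they are constant on $\mathcal P\setminus\Sigma$, and this set contains
points with either sign of $b$.

\medskip
\noindent\emph{Step 3: If $b<0$, then $d_+(P)=0$.} Fix such a point
$P\in\mathcal P\setminus\Sigma$. In this step we write $(v,w)$ for $(v-b,w-c)$ and drop
the index $P$. Then $v_0=v(0)>0$. Let $w_0=w(0)$ and $p=-w_0/v_0$. Expanding the
inequality $\Delta(0,x)\geq0$, we find
\[
v_0\,(v(x)-p\cdot x)\geq g(x)+\tfrac12v_0^2\qquad\text{for }x\in\overline B\,.
\]
In particular,
\begin{equation}\label{eq:half}
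v-p\cdot x>0\qquad\text{on }\overline B\cap\{g\geq0\}\,.
\end{equation}

Let $W=B\cap\{g>0,\ s>0\}$. At a zero of $\nabla g$ we have $g=s^2/2$ by \eqref{eq:gs}.
So $W$ contains all zeros of $\nabla g$ in $B\cap\{s>0\}$, and
$d_+(P)=\deg(\nabla g,W,0)$. Consider the homotopy
\[
H_\lambda=2\nabla g-\lambda s\,(u-p)\,,\qquad0\leq\lambda\leq1\,.
\]
We claim that it has no zeros on $\partial W$. Since $g<0$ on $\partial B$, each point of
$\partial W$ satisfies either $s=0$, or $g=0$ and $s>0$. In the first case
$H_\lambda=2\nabla g$, which is nonzero because $P\notin\Sigma$. In the second case we use
\eqref{eq:gs}, the identity $x\cdot u=v-s$, and \eqref{eq:half} to get
\[
x\cdot H_\lambda=-(1-\lambda)s^2-\lambda s\,(v-p\cdot x)<0\,.
\]
This proves the claim, and so $d_+(P)=\deg(H_1,W,0)$.

The zeros of $H_1$ in $\overline W$ form a compact subset of $W$. Choose an open set
$W'\Subset W$ that contains them. On $W$ we have
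\[
H_1=-s\,(\hat u-p)\,,
\]
where $\hat u$ is the horizontal map from Lemma \ref{lem:inv}. Since $s>0$ on
$\overline{W'}$, Proposition \ref{prop:degree} gives
\[
d_+(P)=(-1)^n\deg(\hat u,W',p)=0\,.
\]

\medskip
\noindent\emph{Step 4: Conclusion.} The substitution $(v,b)\mapsto(-v,-b)$ preserves
\eqref{eq:vk} and $g_P$, and it reverses the sign of $s_P$. So Step 3 also shows that
$d_-(P)=0$ if $b>0$. By Step 2, both $d_+$ and $d_-$ vanish on all of
$\mathcal P\setminus\Sigma$. This contradicts \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ruled}]
Let $j=r(\alpha)+1$. Then $2\leq j\leq n$ and $\alpha>j/(2j-1)$. Fix a point of $U$ and
normalize as in Section \ref{sec:null}. We may replace $U$ by a ball centered at $0$ on
which $x\mapsto\xi$ is a diffeomorphism onto its image. Then $y$ is $1$-Lipschitz, and
\[
F=\{x\in U:y(x)=(x,0)\}
\]
is convex by Lemma \ref{lem:split}. If $\Delta(0,\xi(x))=0$, then $|y(x)|=|x|$. In this
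case $y$ is linear on $[0,x]$, so that $x\in F$ and $\xi(x)=x$. Thus the zero set of
$\Delta(0,\cdot)$ is contained in $F$.

Let $B$ be a ball centered at $0$ with $\overline B\subset\xi(U)$. Let
$\Pi\subset\R^n$ be any linear subspace of dimension $j$, with orthogonal projection
$\pi$. The restriction of $(v,\pi w)$ to $\Pi$ solves \eqref{eq:vk} in dimension $j$,
and its function $\Delta$ is the restriction of the original one. By Proposition
\ref{prop:hull} in dimension $j$,
\[
0\in\conv(F\cap\Pi\cap\partial B)\,.
\]
Since $F$ is convex, $F\cap\Pi$ contains a segment with $0$ in its interior.

Again by convexity,
\[
E=\{h\in\R^n:\pm th\in F\text{ for some }t>0\}
\]
is a linear subspace, and $F$ contains a neighborhood of $0$ in $E$. We have shown that
$E$ meets every $j$-dimensional subspace nontrivially. Hence
$\dim E\geq n-j+1=n-r(\alpha)$. By Lemma \ref{lem:twist}, $Dy$ is constant on $F$. This
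proves the theorem.
\end{proof}

The remaining proofs use the following consequence of Lemma \ref{lem:twist} and Theorem
\ref{thm:ruled}. Let $U$ be convex and $0\in U$, let $\ell(x)=y(0)+Dy(0)x$, and let
$F=\{x\in U:y(x)=\ell(x)\}$. This set is convex and relatively closed in $U$, and
$Dy=Dy(0)$ on $F$. So every ruling through a point of $F$ lies in $F$, which means that
\begin{equation}\label{eq:discs}
\text{every point of $F$ is the center of an $(n-r(\alpha))$-dimensional disc in $F$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:local}]
(i) Let $z\in\nu(\overline W)$, and let $a$ be a point of maximal norm in the compact
set $\overline W\cap\nu^{-1}(z)$. If $a\in W$, then by Theorem \ref{thm:ruled} this set
contains a segment centered at $a$, and one of its endpoints has larger norm. So
$a\in\partial W$, and $z\in\nu(\partial W)$. The degree vanishes at all points outside
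$\nu(\overline W)$, which gives the second statement.

(ii) By \eqref{eq:discs}, all extreme points of $\overline F$ lie on the unit sphere.
Hence $0=\sum_i\lambda_ix_i$ is a convex combination of points $x_i\in\overline F$ with
$|x_i|=1$. The points $\ell(x_i)$ belong to the closure of $y(U)$, and for every
$c\in\R^{n+1}$,
\[
\sum_i\lambda_i|\ell(x_i)-c|^2=1+|y(0)-c|^2\geq1\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
(i) Write the closed convex set $F$ as $F=F'+E$, where $E$ is a linear subspace and
$F'\subset E^\perp$ contains no line. Let $a$ be an extreme point of $F'$. Every disc in
$F$ with center $a$ is parallel to $E$, so \eqref{eq:discs} gives $\dim E\geq n-r$.
Choose a subspace $E_0\subset E$ of dimension $n-r$, and let $L=Dy(0)$. By Lemma
\ref{lem:split}, for $x'\in E_0^\perp$ and $x''\in E_0$ we have
\[
y(x'+x'')=y(x')+Lx''\,,\qquad y(x')-y(0)\perp LE_0\,.
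\]
This is the asserted form of $y$. An isometric immersion of a closed flat manifold
would lift to a bounded isometric immersion of its universal cover $\R^n$. This is
impossible, because $n-r\geq1$.

(ii) Extend $y:S^n\to S^{n+1}$ to a positively one-homogeneous map
$y:\R^{n+1}\to\R^{n+2}$. The extension is $1$-Lipschitz, and on
$\R^{n+1}\setminus\{0\}$ it is an isometric immersion of class $C^{1,\alpha}_\loc$.
Since $r\leq n-1$, Theorem \ref{thm:ruled} in dimension $n+1$ shows that it is $2$-ruled
there. Fix $a\in S^n$, let $L=Dy(a)$, and set
\[
C=\{x\in\R^{n+1}:y(x)=Lx\}\,.
\]
This is a closed convex cone by Lemma \ref{lem:split}, and it contains $a$ by
homogeneity.

Suppose that $C$ contains no line, and let $x\neq0$ be a point on an extreme ray. The
segment $[a,x]$ avoids the origin, so $Dy(x)=L$ by Lemma \ref{lem:twist}. Then the
two-dimensional ruling through $x$ lies in $C$, which is impossible on an extreme ray.

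Hence $C$ contains a line, with unit direction $e$, say. By Lemma \ref{lem:split} and
homogeneity, for all $x\in\R^{n+1}$ and $t>0$,
\[
y(x)=y(x+te)-y(te)=t\,\big(y(e+x/t)-y(e)\big)\,.
\]
Letting $t\to\infty$, we obtain $y(x)=Dy(e)x$. Since $Dy(e)$ is a linear isometry, the
theorem is proved.
\end{proof}

\begin{remark}
The hypothesis $\alpha>n/(2n-1)$ is used in Proposition \ref{prop:degree} and in Lemma
\ref{lem:sard}, each time through the factor $\e^{(2n-1)\alpha-n}$. For $n=2$,
Proposition \ref{prop:degree} is false for horizontal maps with $\alpha<2/3$, by the
H\"older extension theorem of Wenger and Young \cite{WY}. Their maps are not
constructed as gradients, so this does not show that the exponent in Theorem
\ref{thm:ruled} is optimal.
\end{remark}

\end{document}
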